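# Gaussian rough paths without complementary Young regularity, and Hörmander's theorem without roughness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Friz and Victoir showed that a Gaussian process with independent components lifts to a rough path when its covariance has finite two-dimensional $\rho$-variation for some $\rho<2$. The main probabilistic theorems about the resulting differential equations have required a second hypothesis, complementary Young regularity, which can fail when $\rho\ge3/2$. We remove it from the Cass–Litterer–Lyons tail estimate, from Malliavin smoothness, and from the support theorem. For integrability, the range $\rho<2$ and the tail exponent $2/\rho$ are optimal. We then prove Hörmander's theorem by an argument that uses neither Norris' lemma nor any roughness of the noise. It contains the theorem of Cass, Hairer, Litterer and Tindel with two of their four additional hypotheses removed. It also applies when the only nondegeneracy assumption is that smooth functions belong to the Cameron–Martin space.

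## 1. Introduction

Let $X=(X^1,\dots,X^d)$ be a continuous centred Gaussian process on $[0,1]$ with independent components and $X_0=0$. Let $R_j$ be the covariance of $X^j$, and let $\mathcal H=\bigoplus_j\mathcal H^j$ be the Cameron–Martin space. We write $x_I=x_{s,t}=x_t-x_s$ for $I=[s,t]$. As in [FV11], $R(A)$ is the increment of $R$ over a rectangle $A$, and $V_\rho(R;A)$ is its $\rho$-variation over grid partitions. The basic hypothesis is

$$V_\rho(R_j;[0,1]^2)<\infty\ \text{ for all } j,\ \text{ for some }\rho\in[1,2).\tag{G}$$

Fix $p\in(2\rho,4)$. Under (G), $X$ has a natural lift to a geometric $p$-rough path $\mathbf X$ [FV10, FV11]. For vector fields $V_0,\dots,V_d\in C_b^\infty(\mathbb R^e;\mathbb R^e)$ one can therefore solve

$$dY=V_0(Y)\,dt+\sum_{j=1}^dV_j(Y)\,d\mathbf X^j,\qquad Y_0=y_0.\tag{1}$$

Let $\Phi_t$ be the flow of (1) and $J_t=\partial\Phi_t(y_0)$ its Jacobian.

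### 1.1 Previous results

*Complementary Young regularity* (CYR) means that $\mathcal H$ embeds in the paths of finite $q$-variation, with $1/p+1/q>1$. For suitable $p$, it holds when $\rho<3/2$ [FV10]. It also holds when (G) is strengthened to finite mixed $(1,\rho)$-variation [FGGR]. It does not follow from (G), as Example 10 shows.

The following results are known under (G) **and CYR**.

* Cass, Litterer and Lyons [CLL] proved a tail estimate which gives all moments of $J_t$.
* Inahama [I] proved that $Y_t$ is smooth in the sense of Malliavin.
* Friz and Victoir [FVb, §15.8] identified the support of $\mathbf X$.

Gassiat and Klose [GK] keep a form of CYR and dispense with (G). Bellingeri, Gassiat and Nouaille [BGN] obtain full support when a dense class of Young translations is available.

After [BH, CF, HP], the best general Hörmander theorem I know of is that of Cass, Hairer, Litterer and Tindel [CHLT]. The recent paper [GW] uses the same hypotheses. The theorem concerns identically distributed components satisfying the Hölder form of (G),

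$$V_\rho(R_j;[s,t]^2)\le C(t-s)^{1/\rho}.\tag{2}$$

Let $\mathcal G_I$ be the $\sigma$-field generated by the increments of $X$ to the left and to the right of $I$. Four further hypotheses are imposed:

* **(H1)** CYR holds.
* **(H2)** $\operatorname{Var}(X^j_I\mid\mathcal G_I)\ge c|I|^\alpha$ for some $c,\alpha>0$ and all $I$.
* **(H3)** The index in (H2) satisfies $\alpha<2/\rho$.
* **(H4)** Conditional covariances are nonnegative. In particular, $\operatorname{Cov}(X^j_I,X^j_{I'}\mid\mathcal G_I)\ge0$ for $I'\subset I$.

### 1.2 New results

For a geometric $p$-rough path $\mathbf x$ put
$$\|\mathbf x\|_I^p=\sum_{k=1}^3\ \sup_{(t_i)\subset I}\sum_i|\mathbf x^k_{t_i,t_{i+1}}|^{p/k}.$$
Let $N_a(\mathbf x)$ be the largest number of non-overlapping intervals $I$ with $\|\mathbf x\|^p_I>a$. Up to a change of threshold, it dominates the greedy count of [CLL]. Let $X^{(n)}$ be the polygonal interpolation of $X$ with mesh $2^{-n}$.

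**Theorem 1 (tails).** Assume (G). Let $q\in[1,\rho]$ be such that $\|h\|_{q\text{-var}}\le C_0|h|_{\mathcal H}$ on $\mathcal H$; the value $q=\rho$ is always allowed. For every $a>0$ there are $c,C>0$ such that
$$P(N_a(\mathbf X)>u)\le C\exp(-cu^{2/q}),\qquad u\ge0.$$
The same bound holds for the lifts of $X^{(n)}$, uniformly in $n$.

This is the estimate of [CLL] with the hypothesis $1/p+1/q>1$ deleted.

**Theorem 2 (moments and smoothness).** Assume (G), and let
$$M_k=\sup_t\max_{1\le l\le k}\big(\|\partial^l\Phi_t\|_\infty+\|\partial^l\Phi_t^{-1}\|_\infty\big).$$
Then $P(\log M_k>u)\le C\exp(-cu^{2/q})$, so $M_k$ has all moments. Moreover $Y_t,J_t,J_t^{-1}\in\mathbb D^\infty$, with Sobolev norms bounded uniformly in $t$.

**Theorem 3 (support).** Under (G), the support of $\mathbf X$ in the $p$-variation topology is the closure of the set of Young lifts of elements of $\mathcal H$.

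For Hörmander's theorem, call $h\in\mathcal H^j$ a *step across* $I=[s,t]$ if $h=0$ on $[0,s]$ and $h=1$ on $[t,1]$. Our nondegeneracy condition is the following.

**(ND)** There are $T_0>0$, $C,m<\infty$ and $\alpha<2/\rho$ such that, for each $j$ and each dyadic interval $I\subset[0,T_0]$, some step $h\in\mathcal H^j$ across $I$ satisfies one of:

* (i) $|h|_{\mathcal H}^2\le C|I|^{-\alpha}$;
* (ii) $\|h\|_{1\text{-var}}\le C$ and $|h|_{\mathcal H}\le C|I|^{-m}$.

**Theorem 4 (Hörmander).** Assume (2) with $\rho<2$, and (ND). Suppose that the smallest family of vector fields containing $V_1,\dots,V_d$ and closed under $W\mapsto[V_i,W]$, $0\le i\le d$, spans $\mathbb R^e$ at $y_0$. Then $Y_T$ has a smooth density for every $T\in(0,1]$.

**Corollary 5.** Under (2) with $\rho<2$, condition (ND) holds, so that Theorem 4 applies, if each component satisfies one of the following:

* (a) (H2) and (H3);
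* (b) (H2) and (H4);
* (c) $\mathcal H^j$ contains $\int_0^\cdot g$ for every $g\in C^\infty(\mathbb R)$ supported in $[0,1]$.

Thus (H1) can be deleted from [CHLT], together with either one of (H3) and (H4). One cannot delete both of these (Example 11). Case (c) includes noises with $C^k$ sample paths for any finite $k$.

Condition (ND) is also preserved when an independent Gaussian process with independent components is added to $X$, because this enlarges the Cameron–Martin unit ball.

Proposition 12 shows that the tail exponent $2/\rho$ cannot be improved under (G). It also shows that at $\rho=2$ the Jacobian can fail to be integrable even though the lift exists.

### 1.3 Method

Without CYR, the mixed iterated integrals of $X$ and $h\in\mathcal H$ are not Young integrals. However, those linear in $h$ are Malliavin derivatives of $\mathbf X$, so they can be bounded probabilistically for all $h$ at once. The remaining ones follow by sewing. The sharp exponent comes from an almost-orthogonality estimate (Lemma 6), which rests on the superadditivity theorem of [FV11].

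For Theorem 4, Norris' lemma is replaced by a small-ball estimate for the values of a process at $N$ consecutive times. The Malliavin derivatives of these values are triangular with respect to steps.

Several ideas are borrowed. The use of Gaussian isoperimetry is from [CLL], and independent copies are from [I]. Malliavin derivatives of iterated integrals appear in [GK], with the Poincaré inequality; we use the reverse inequality. The induction over brackets is classical; see [H].

## 2. Tools

We write $S^k_I(x)$ for the $k$-th iterated integral of $x$ over $I$. We use the following published results.

**(T1)** [FV11, Theorem 1]. Let $|f|_{\sigma\text{-var};A}$ be the $\sigma$-variation of $f$ over all rectangular partitions of $A$. If $\sigma>\rho\ge1$, then $|f|_{\sigma\text{-var};A}\le C_{\rho,\sigma}V_\rho(f;A)$. If $f$ is continuous and this quantity is finite, then $A\mapsto|f|^\sigma_{\sigma\text{-var};A}$ is continuous and superadditive.

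**(T2)** Young–Towghi inequality [T; FV11, Appendix]. If $\sigma<2$ and $f$ vanishes on the left and lower edges of $A$, then $|\int_Af\,dg|\le C_\sigma V_\sigma(f;A)V_\sigma(g;A)$.

**(T3)** [FV10; FVb, Chapter 15], read with (T1). Assume (G) and put $v(I)=\max_jV_\rho(R_j;I^2)$. With $C=C(\rho,d)$,
$$\|h\|_{\rho\text{-var};I}\le Cv(I)^{1/2}|h|_{\mathcal H},\qquad E|\mathbf X_I^k|^2\le Cv(I)^k\quad(k\le3).$$
The lifts of the polygonal and Karhunen–Loève approximations converge to $\mathbf X$ in $p$-variation, in every $L^r$. Under (2), for $\beta<1/(2\rho)$, the $\beta$-Hölder rough path norms of $X^{(n)}$ are bounded in every $L^r$.

**(T4)** [FVb, Chapters 10–11]. The flow of (1) and its derivatives depend continuously on the rough path. Over an interval with $\|\mathbf x\|_I^p\le2$, the flow and its inverse differ from the identity by at most $C(k,p,V)$ in $C_b^k$. For any equation $dZ=\mathcal V(Z)\,d\mathbf x$ and any $p<4$, the error of the third-order Euler approximation on $I$ is at most $C(\|\mathcal V\|_{C_b^3}\|\mathbf x\|_I)^4$.

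**(T5)** Young's point-removal argument. Let $w$ be superadditive and $\theta>1$. Suppose the *defect* $F_{s,t}-F_{s,u}-F_{u,t}$ is bounded by $w(s,t)^\theta$, and the sums of $F$ over partitions tend to zero with the mesh. Then $|F_{s,t}|\le C_\theta w(s,t)^\theta$.

We also use hypercontractivity, Gaussian isoperimetry, and standard Malliavin calculus [N].

## 3. Proof of Theorem 1

### 3.1 Reduction to finite dimension

Polygonal interpolation does not increase the $q$-variation of a path in a normed space. Indeed, the variation sum is convex in the partition points while each stays in its cell, so it is maximised at nodes. Applying this in each variable shows that interpolation does not increase $V_\rho(R_j;[0,1]^2)$.

The Cameron–Martin space of $X^{(n)}$ is the image of $\mathcal H$ under interpolation, with the quotient norm. Hence $C_0$ is also preserved. Finally, $N_a$ is lower semicontinuous under pointwise convergence.

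By (T3) and Fatou's lemma, it therefore suffices to treat a finite sum $X=\sum_m\xi_me_m$. Here the $\xi_m$ are independent standard Gaussians, and the $e_m$ are continuous paths of bounded variation forming an orthonormal basis of $\mathcal H$. Thus $X$ is a standard Gaussian vector in $\mathcal H$. All constants below depend only on $d,\rho,p,q,a,C_0$ and the bound in (G).

Choose $\sigma\in(\rho,p/2)$ and $\beta\in(1/p,1/(2\sigma))$. Put
$$\omega(A)=\sum_j|R_j|^\sigma_{\sigma\text{-var};A},\qquad \nu(A)=\omega(A)^{1/\sigma}.$$
By (T1), $\omega$ is bounded, continuous and superadditive. Reparametrise time by $t+\omega([0,t]\times[0,1])$, normalised to have range $[0,1]$. This leaves $N_a$ unchanged and gives
$$\omega(I\times[0,1])\le C|I|.\tag{3}$$

For $x,h\in\mathcal H$, let $\Lambda_I^k(x,h)=\langle\nabla S_I^k(x),h\rangle$. Expanding in powers of $h$,
$$S^2(x+h)=S^2(x)+\Lambda^2+S^2(h),\qquad S^3(x+h)=S^3(x)+\Lambda^3+Q+S^3(h),\tag{4}$$
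where $Q$ is linear in $x$ and quadratic in $h$.

### 3.2 Almost orthogonality

Let $\mathcal D_n$ be the set of dyadic intervals of length $\delta=2^{-n}$, and put
$$\Theta_n(x)=\sup_{|h|_{\mathcal H}\le1}\sum_{I\in\mathcal D_n}|\Lambda^2_I(x,h)|^2.$$

**Lemma 6.** $E\,\Theta_n(X)\le C\delta^{2/\sigma-1/2}$.

*Proof.* Consider one coordinate $A_I=\int_IX^i_{s,u}\,dX_u^j$, where $I=[s,t]$. Its contribution to $\Theta_n$ is at most the operator norm of the Gram matrix $G_{II'}=\langle\nabla A_I,\nabla A_{I'}\rangle$, hence at most its Hilbert–Schmidt norm. We claim that
$$E\,G_{II'}^2\le C\delta^{2/\sigma}\nu(I\times I')^2.\tag{5}$$
Since $2/\sigma>1$, superadditivity and (3) give $\sum_{I,I'}\nu(I\times I')^2\le C\delta^{2/\sigma-1}$. So (5) gives $\sum_{I,I'}E\,G_{II'}^2\le C\delta^{4/\sigma-1}$, which proves the lemma.

If $i=j$, then $G_{II'}=X_I^iX_{I'}^iR_i(I\times I')$, and (5) is immediate.

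Let $i\ne j$ and $I'=[s',t']$. The gradients have components in $\mathcal H^j$ and $\mathcal H^i$. The $\mathcal H^j$ components contribute $B(X^i,X^i)$ to $G_{II'}$, where
$$B(f,g)=\int_{I\times I'}f_{s,u}\,g_{s',v}\,dR_j(u,v).$$
Since also $A_I=\int_IX^j_{u,t}\,dX^i_u$, the other contribution has the same form after reversing time. By Wick's formula,
$$E\,B(X^i,X^i)^2\le\Big(\sum_mB(e_m^i,e_m^i)\Big)^2+2\sum_{m,m'}B(e_m^i,e_{m'}^i)^2.$$

The first sum equals $\int_{I\times I'}R_i([s,u]\times[s',v])\,dR_j(u,v)$. By (T2) and (3), its square is at most $C\nu(I\times I')^4\le C\delta^{2/\sigma}\nu(I\times I')^2$.

The second sum equals $\int_{I\times I'}\Psi\,dR_j$, where
$$\Psi(u,v)=B\big(R_i([s,u]\times[s,\cdot]),\ R_i([s',v]\times[s',\cdot])\big).$$
This function vanishes on the left and lower edges. For intervals $U\subset I$ and $U'\subset I'$, (T2) gives
$$|\Psi(U\times U')|\le C\,\nu(U\times I)\,\nu(U'\times I')\,\nu(I\times I').$$
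Summing $\sigma$-th powers over a grid yields $V_\sigma(\Psi;I\times I')\le C\delta^{2/\sigma}\nu(I\times I')$. One more application of (T2) proves (5). ∎

### 3.3 A set of probability one half

A polynomial $F$ of degree at most $k$ in a standard Gaussian vector satisfies $E|\nabla F|^2\le kEF^2$, by its Hermite expansion. Use (T3) with exponent $\sigma$, together with (3) and hypercontractivity. For $k\le3$, both $S_I^k(X)$ and $\nabla S_I^k(X)$ then have $L^r$ norm at most $C_r|I|^{k/(2\sigma)}$.

Since $\beta<1/(2\sigma)$, Markov's inequality, Lemma 6 and a union bound give a constant $K$ and a closed set $\mathcal A\subset\mathcal H$ with $P(X\in\mathcal A)\ge1/2$, on which
$$|S_I^k(x)|+|\nabla S_I^k(x)|\le K|I|^{k\beta}\quad(k\le3),\tag{6}$$
$$\Theta_n(x)\le K2^{-n(4\beta-1/2)},\tag{7}$$
for all dyadic $I$ and all $n$.

After enlarging $K$, (6) holds for all intervals. To see this, fix $|h|_{\mathcal H}\le1$ and consider the multiplicative functional $g=S(x+\lambda h)$ modulo $\lambda^2$, with $|b+\lambda b'|=|b|+|b'|$. The quantity $\max_{k\le3}(k!|g^k|)^{1/k}$ is subadditive under products, and is at most $C|I|^\beta$ on dyadic intervals. An interval with dyadic endpoints is a finite union of non-overlapping dyadic intervals, at most two of each length. Summing a geometric series and using continuity proves the assertion.

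### 3.4 The translation estimate

**Lemma 7.** If $x\in\mathcal A$, $r\ge1$ and $|h|_{\mathcal H}\le r$, then $N_a(S(x+h))\le Cr^q$.

*Proof.* We construct a superadditive function $w$ with $w(0,1)\le Cr^q$ such that
$$|S^k_{s,t}(x+h)|\le Cw(s,t)^{k/p}\quad(k\le3)\qquad\text{whenever }w(s,t)\le1.\tag{8}$$
This suffices. Indeed, (8) gives $\|S(x+h)\|_I^p\le Cw(I)$ when $w(I)\le1$. Each interval counted by $N_a$ therefore has $w(I)\ge\min(1,a/C)$.

In both cases below, $w(s,t)\ge(t-s)+\|h\|^q_{q\text{-var};[s,t]}$. On intervals with $w\le1$, (6) and Young's inequality then give
$$|S^k(x)|\le Cw^{k/p},\qquad|S^k(h)|\le Cw^{k/q}.$$
By Chen's relation, the defects of the mixed terms in (4) are sums of tensor products of the following pairs:

* for $\Lambda^2$: $(x,h)$;
* for $\Lambda^3$: $(x,\Lambda^2)$ and $(h,S^2(x))$;
* for $Q$: $(x,S^2(h))$ and $(h,\Lambda^2)$.

The partition sums of these three terms tend to zero, since $x$ and $h$ are continuous and of bounded variation.

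Suppose we know that
$$|\Lambda^2|\le Cw^{2/p},\qquad|\Lambda^3|\le Cw^{3/p}\qquad\text{when }w\le1.\tag{9}$$
Then the defect of $Q$ is at most $Cw^{2/p+1/q}$. We have $2/p+1/q>1$, because $p<4$ and $q<2$. So (T5) gives $|Q|\le Cw^{2/p+1/q}\le Cw^{3/p}$, and (8) follows. It remains to arrange (9).

*Case $q\le4/3$.* Take $w(s,t)=(t-s)+\|h\|^q_{q\text{-var};[s,t]}$. Here $1/p+1/q>1$, so (T5) gives first $|\Lambda^2|\le Cw^{1/p+1/q}$ and then $|\Lambda^3|\le Cw^{2/p+1/q}$. These imply (9).

*Case $q>4/3$.* Put $\epsilon=p\beta-1>0$, and define
$$w_1(s,t)=\sum_{n:\,2^n\ge r^{4/3}}2^{\epsilon n}\sum_{I\in\mathcal D_n,\ I\subset[s,t]}|\Lambda_I^2|^{p/2},$$
$$w(s,t)=r^{4/3}(t-s)+\|h\|^q_{q\text{-var};[s,t]}+w_1(s,t).$$
These functions are superadditive. By Hölder's inequality and (7), with $\delta=2^{-n}$,
$$\sum_{I\in\mathcal D_n}|\Lambda_I^2|^{p/2}\le\delta^{p/4-1}\big(Kr^2\delta^{4\beta-1/2}\big)^{p/4}=Cr^{p/2}\delta^{\epsilon+p/8}.$$
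Hence $w_1(0,1)\le Cr^{p/2-p/6}\le Cr^{4/3}$, and so $w(0,1)\le Cr^q$.

By (6), $|\Lambda^3_{s,t}|\le Kr(t-s)^{3/p}\le Kw(s,t)^{3/p}$, since $p/3<4/3$.

For $\Lambda^2$, let $w(s,t)\le1$. By approximation from inside, we may assume that $s,t$ are dyadic. Split $[s,t]$ into dyadic intervals $I_l=[s_l,t_l]$, at most two of each length. Chen's relation gives
$$\Lambda^2_{s,t}=\sum_l\Lambda^2_{I_l}+\sum_l\big(h_{s,s_l}\otimes x_{I_l}+x_{I_l}\otimes h_{t_l,t}\big).$$
Each $I_l$ has length at most $r^{-4/3}$, so it occurs in $w_1(s,t)$. Thus $|\Lambda^2_{I_l}|\le(|I_l|^\epsilon w)^{2/p}$, and the first sum is at most $Cw^{2/p}$. The second is at most $Cw^{1/q}(t-s)^\beta\le Cw^{2/p}$. This proves (9). ∎

By Gaussian isoperimetry, $X$ lies within $\mathcal H$-distance $r$ of $\mathcal A$ with probability at least $1-e^{-r^2/2}$. Lemma 7 gives $P(N_a>Cr^q)\le e^{-r^2/2}$ for $r\ge1$, which proves Theorem 1. ∎

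## 4. Proof of Theorem 2

Cut $[0,1]$ successively at the times when $\|\mathbf X\|^p_I$ reaches $2$. This produces at most $N_1(\mathbf X)+1$ intervals. By (T4) and the chain rule,
$$M_k\le C^{N_1(\mathbf X)+1},\qquad\sup_t|Y_t-y_0|\le C(N_1(\mathbf X)+1).\tag{10}$$
Theorem 1 gives the tail bound. Since $2/q>1$, all moments are finite, also uniformly for the polygonal approximations.

Let $X^{[1]},\dots,X^{[k]}$ be independent copies of $X$. The process $(X,X^{[1]},\dots,X^{[k]})$ satisfies (G). Drive the following system by its $n$-th polygonal approximation:
$$dY=V_0(Y)\,dt+\sum_jV_j(Y)\Big(dX^j+\sum_{l=1}^k\sin(\lambda_l)\,dX^{[l],j}\Big),\qquad d\lambda=0.\tag{11}$$
Its vector fields are $C_b^\infty$ in $(Y,\lambda)$. By (10), every derivative of its flow is bounded in every $L^r$, uniformly in $t$ and $n$.

Let $F$ be a coordinate of $Y_t^{(n)}$ or $J_t^{(n)}$, the solution and Jacobian driven by $X^{(n)}$. It is a smooth function of finitely many Gaussian variables. Let $F^\lambda$ be its analogue for (11). Then $\partial_{\lambda_1}\cdots\partial_{\lambda_k}F^\lambda|_{\lambda=0}$ is the $k$-th derivative of $F$ in the directions of the $k$ copies. By multilinearity and independence,
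$$\|D^kF\|^2_{\mathcal H^{\otimes k}}=E\Big[\big|\partial_{\lambda_1}\cdots\partial_{\lambda_k}F^\lambda|_{\lambda=0}\big|^2\ \Big|\ X\Big].\tag{12}$$
Hence all Sobolev norms of $Y_t^{(n)}$ and $J_t^{(n)}$ are bounded uniformly in $t$ and $n$. The same holds for the inverse Jacobians, by (10) and $D(J^{-1})=-J^{-1}(DJ)J^{-1}$.

By (T3), (T4) and the moment bounds, these variables converge in every $L^r$ to $Y_t,J_t,J_t^{-1}$. The limits therefore lie in $\mathbb D^\infty$ with the same bounds [N, Lemma 1.5.3]. ∎

The inequality $\|DF\|_{L^2}^2\le C\|F\|_{L^2}\|F\|_{\mathbb D^{2,2}}$ shows that the first Malliavin derivatives also converge in $L^2$, and hence in every $L^r$. We use this in the next section.

## 5. Proof of Theorem 4

Decrease $T_0$ so that it is a power of $1/2$ and $T_0\le T$. Increase $m$ so that all the steps in (ND) satisfy $|h|_{\mathcal H}\le C|I|^{-m}$. In this section choose
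$$\max(\tfrac14,\tfrac\alpha4)<\beta<\tfrac1{2\rho},\qquad\kappa=\min(\tfrac\beta2,\,2\beta-\tfrac\alpha2)>0,\qquad\theta=\min(4\beta,1+\beta)>1.$$
For a unit vector $v$ and a vector field $W\in C_b^\infty$, put
$$f^W(t)=\langle v,J_t^{-1}W(Y_t)\rangle.$$

The symbol $\mathcal O(b)$ denotes a random variable whose $L^r$ norm is at most $C_rb$ for every $r$. The symbol $O(\varepsilon^\infty)$ denotes a quantity that is $O(\varepsilon^r)$ for every $r$. All bounds are uniform in $v$, in the time intervals, and in the approximation index $n$.

### 5.1 Local expansions

Consider a system $dZ=\mathcal V_0(Z)\,dt+\sum_{i\ge1}\mathcal V_i(Z)\,dx^i$, where $x$ is the $n$-th polygonal approximation of finitely many independent copies of $X$. Call it *tame* if the $\mathcal V_i$ and all their derivatives have polynomial growth, and $\sup_t|Z_t|=\mathcal O(1)$.

For a tame system, and a smooth function $F$ with the same growth property,
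$$\begin{aligned}F(Z_t)-F(Z_s)={}&\mathcal V_0F(Z_s)(t-s)\\&+\sum_{k=1}^3\sum_{i_1,\dots,i_k\ge1}\mathcal V_{i_1}\cdots\mathcal V_{i_k}F(Z_s)\,S_{s,t}^{i_1\dots i_k}(x)+\mathcal O((t-s)^\theta).\end{aligned}\tag{13}$$
To prove this, append $F(Z)$ as a coordinate, cut off the vector fields outside a ball of radius one more than the supremum of the solution, and apply (T4) with variation exponent $1/\beta$. The cut-off fields have $C^3_b$ norm $\mathcal O(1)$, so the Euler error is $\mathcal O((t-s)^{4\beta})$. The omitted Euler terms contain $dt$ and at least one other differential, so they are $\mathcal O((t-s)^{1+\beta})$.

In particular, increments of $F(Z)$ are $\mathcal O((t-s)^\beta)$. The remainder after the terms with $k=1$ is $\mathcal O((t-s)^{2\beta})$.

From now on $Z=(Y,J,J^{-1})$. This system is tame by Section 4, and its vector fields are
$$\mathcal V_i(y,A,B)=\big(V_i(y),\ V_i'(y)A,\ -BV_i'(y)\big).$$
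Applying $\mathcal V_i$ to the function $BW(y)$ gives $B[V_i,W](y)$. Thus (13) expands $f^W$ in terms of brackets. It passes to the limit $n\to\infty$ by Fatou's lemma. By Kolmogorov's criterion, each $f^W$ has $\kappa$-Hölder norm $\mathcal O(1)$.

**Lemma 8.** Let $h\in\mathcal H^j$ be the step across $I=[s,t]$ given by (ND). Then:

* (a) $D_hf^W(u)=0$ for $u\le s$;
* (b) $D_hf^W(t)=f^{[V_j,W]}(t)+\mathcal O(|I|^\kappa)$;
* (c) $\langle v,J_T^{-1}D_hY_T\rangle=f^{V_j}(t)+\mathcal O(|I|^\kappa)$.

*Proof.* By the last remark of Section 4, it suffices to treat polygonal approximations having $s,t$ as nodes. Then $D_h$ is differentiation along the interpolation $h^{(n)}$, which is $0$ before $s$ and $1$ after $t$. This gives (a), and also $J_T^{-1}D_hY_T=J_t^{-1}D_hY_t$. By the chain rule, (b) and (c) follow from
$$D_hZ_t=\mathcal V_j(Z_t)+\mathcal O(|I|^\kappa).\tag{14}$$

*Case (i) of (ND).* Put $\mathcal R=Z_{s,t}-\sum_{i\ge1}\mathcal V_i(Z_s)X^i_{s,t}$. Let $\dot Z$ be the derivative of $Z$ in the direction of an independent copy $X'$. The system $(Z,\dot Z)$ is tame, by the bounds for (11). The derivative of $\mathcal R$ in the direction $X'$ is
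$$\dot Z_{s,t}-\sum_{i\ge1}\mathcal V_i'(Z_s)\dot Z_sX^i_{s,t}-\sum_{i\ge1}\mathcal V_i(Z_s)(X')^i_{s,t}.$$
This is exactly the first-order remainder for $\dot Z$, so it is $\mathcal O(|I|^{2\beta})$. As in (12), it follows that $|D\mathcal R|_{\mathcal H}=\mathcal O(|I|^{2\beta})$. Since $D_hZ_s=0$ and $h_{s,t}=1$,
$$D_hZ_t=\mathcal V_j(Z_s)+D_h\mathcal R=\mathcal V_j(Z_t)+\mathcal O(|I|^\beta)+\mathcal O(|I|^{2\beta-\alpha/2}).$$

*Case (ii) of (ND).* Let $\mathcal J$ be the Jacobian of the $Z$-system. The entries of $\mathcal J$ and $\mathcal J^{-1}$ are polynomials in those of $J$, $J^{-1}$ and $\partial^2\Phi(y_0)$. So $(Z,\mathcal J,\mathcal J^{-1})$ is tame. Variation of constants gives
$$D_hZ_t=\int_s^t\mathcal J_t\mathcal J_u^{-1}\mathcal V_j(Z_u)\,dh_u^{(n)}.$$
The integrand is $\mathcal V_j(Z_t)+\mathcal O(|I|^\beta)$. The deterministic measure $dh^{(n)}$ has mass one and bounded total variation, so Minkowski's inequality gives (14). ∎

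### 5.2 Two probabilistic estimates

**Lemma 9.** Let $G_1,\dots,G_N\in\mathbb D^\infty$, and let $\Delta$ be the determinant of $\Gamma=(\langle DG_k,DG_l\rangle)_{k,l}$. Then
$$P\big(\max_k|G_k|\le\varepsilon,\ \Delta\ge\lambda\big)\le C\varepsilon^N\lambda^{-2N}.$$
The constant depends only on $N$ and on bounds for finitely many Sobolev norms of $G$.

*Proof.* We integrate by parts without inverting $\Gamma$. Put $u_i=\sum_k(\operatorname{adj}\Gamma)_{ik}DG_k$, so that $\langle D\varphi(G),u_i\rangle=\Delta\,\partial_i\varphi(G)$. Let $D^*$ be the divergence. For $\Psi\in\mathbb D^\infty$ and an integer $l\ge0$,
$$E[\partial_i\varphi(G)\Delta^{l+2}\Psi]=E[\varphi(G)\Delta^l\Psi'],\qquad\Psi'=\Delta D^*(\Psi u_i)-(l+1)\Psi\langle D\Delta,u_i\rangle\in\mathbb D^\infty.$$
Applying this $N$ times gives $|E[\partial_1\cdots\partial_N\varphi(G)\Delta^{2N}]|\le C\|\varphi\|_\infty$.

Take $\varphi(z)=\prod_k\chi(z_k)$, where $\chi\in C_b^\infty$, $0\le\chi\le3\varepsilon$ and $\chi'\ge1_{[-\varepsilon,\varepsilon]}$. The lemma follows. ∎

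Below, $\|\cdot\|_\infty$ is the supremum over $[0,T_0]$, and $t_I$ is the right endpoint of $I$.

**Grid estimate.** Suppose $g$ has $\kappa$-Hölder norm $\mathcal O(1)$, and $a_I=g(t_I)+\mathcal O(|I|^\kappa)$ for dyadic $I\subset[0,T_0]$. Fix $N$. For small $\eta$, choose a dyadic length $\delta\asymp\eta^{2/\kappa}$. Outside an event of probability $O(\eta^\infty)$,
$$\|g\|_\infty>\eta\ \Longrightarrow\ |a_I|\ge\eta/2\ \text{ for some $N$ consecutive dyadic intervals of length }\delta.\tag{15}$$

Indeed, each error $a_I-g(t_I)$ is $\mathcal O(\eta^2)$, and so is the maximal oscillation of $g$ over distances at most $N\delta$. There are at most $\delta^{-1}$ intervals. By Markov's inequality with arbitrarily high moments, all these quantities are at most $\eta/4$ outside an event of probability $O(\eta^\infty)$. Now take a block of $N$ intervals containing a point where $|g|>\eta$.

### 5.3 Induction over brackets

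For a finite set $\mathcal W$ of $C_b^\infty$ vector fields, put $\|\mathcal W\|=\max_{W\in\mathcal W}\|f^W\|_\infty$. Call $\mathcal W$ *good* if
$$\sup_{|v|=1}P(\|\mathcal W\|\le\varepsilon)=O(\varepsilon^\infty).$$
Supersets of good sets are good.

**Step 1.** *If $W\in\mathcal W$, $j\ge1$, and $\mathcal W\cup\{[V_j,W]\}$ is good, then $\mathcal W$ is good.*

Put $g=f^{[V_j,W]}$ and $a_I=D_{h_I}f^W(t_I)$, where $h_I\in\mathcal H^j$ is the step across $I$. By Lemma 8(b), (15) applies.

Fix $N$ and consecutive intervals $I_1,\dots,I_N$ of length $\delta$. Put $G_k=f^W(t_{I_k})$. By Lemma 8(a), $h_{I_k}$ is orthogonal to $DG_1,\dots,DG_{k-1}$. The distance from $DG_k$ to their span is therefore at least $|a_{I_k}|/|h_{I_k}|_{\mathcal H}$. A Gram determinant is the product of the squares of these distances. So if all $|a_{I_k}|\ge\eta/2$, then
$$\Delta\ge(c\eta\delta^m)^{2N}.$$

The Sobolev norms of the $G_k$ are uniformly bounded, by Theorem 2. Apply Lemma 9 and sum over the at most $\delta^{-1}$ blocks:
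$$P(\|f^W\|_\infty\le\varepsilon,\ \|g\|_\infty>\eta)\le C_N\,\varepsilon^N\delta^{-1}(\eta\delta^m)^{-4N^2}+O(\eta^\infty).$$
Take $\eta=\varepsilon^\gamma$, with $\gamma=\gamma(N)\in(0,1)$ so small that the first term is $O(\varepsilon^{N-1})$. Then
$$P(\|\mathcal W\|\le\varepsilon)\le P\big(\|\mathcal W\cup\{[V_j,W]\}\|\le\varepsilon^\gamma\big)+O(\varepsilon^{N-1})=O(\varepsilon^{N-1}).$$
Since $N$ was arbitrary, $\mathcal W$ is good.

**Step 2.** *The same statement holds for $j=0$.*

Let $\mathcal W'$ consist of $\mathcal W$ and all fields obtained from $W$ by at most three brackets with $V_1,\dots,V_d$. By repeated use of Step 1, it suffices to show that $\mathcal W'$ is good.

Put $g=f^{[V_0,W]}$ and choose a dyadic length $\delta\asymp\varepsilon^{1/2}$. On the event $\|\mathcal W'\|\le\varepsilon$, (13) gives, for each grid interval $[s,s+\delta]\subset[0,T_0]$,
$$\delta\,|g(s)|\le\mathcal O(\varepsilon)+\mathcal O(\delta^\theta).$$
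Let $\kappa'=\min(\kappa,\theta-1)$. By Hölder continuity, on this event $\|g\|_\infty$ is bounded by the maximum of at most $\delta^{-1}$ variables, each of which is $\mathcal O(\varepsilon^{\kappa'/2})$. Hence
$$P(\|\mathcal W'\|\le\varepsilon,\ \|g\|_\infty>\varepsilon^{\kappa'/4})=O(\varepsilon^\infty).$$
Since $\mathcal W'\cup\{[V_0,W]\}$ is good, so is $\mathcal W'$.

**Step 3: conclusion.** Start from $\{V_1,\dots,V_d\}$ and add one bracket at a time. By hypothesis we reach a finite set spanning $\mathbb R^e$ at $y_0$. That set is good, because $f^W(0)=\langle v,W(y_0)\rangle$. By Steps 1 and 2, $\{V_1,\dots,V_d\}$ is good.

Let $\Gamma_T$ be the Malliavin matrix of $Y_T$, and put $\mathcal C=J_T^{-1}\Gamma_T(J_T^{-1})^\top$. For each nonzero $h\in\mathcal H$,
$$\langle v,\mathcal Cv\rangle\ge\langle v,J_T^{-1}D_hY_T\rangle^2/|h|_{\mathcal H}^2.$$
By Lemma 8(c), we may apply (15) with $N=1$ to each $g=f^{V_j}$. This gives
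$$\sup_{|v|=1}P\big(\langle v,\mathcal Cv\rangle<c\,\eta^{2+4m/\kappa}\big)=O(\eta^\infty).$$
The entries of $\mathcal C$ have all moments, so $(\det\mathcal C)^{-1}$ has all moments [N, Lemma 2.3.1]. By Theorem 2, so does $(\det\Gamma_T)^{-1}$. Since $Y_T\in\mathbb D^\infty$, it has a smooth density [N, §2.1]. ∎

### 5.4 Proof of Corollary 5

For (a) and (b), put $\zeta=X_I^j-E[X_I^j\mid\mathcal G_I]$ and $h_u=E[\zeta X_u^j]/E\zeta^2$. This is a step across $I$, and (H2) gives $|h|^2_{\mathcal H}=1/E\zeta^2\le C|I|^{-\alpha}$. Under (H3), this is case (i) of (ND). Under (H4), $h$ is nondecreasing, so case (ii) holds.

For (c), apply the closed graph theorem on the Fréchet space of smooth functions supported in $[0,1]$. It gives $|\int_0^\cdot g|_{\mathcal H}\le C\|g\|_{C^k}$ for some $k$. Let $g$ be a fixed nonnegative bump function, rescaled to have support in $I$ and integral one. This gives case (ii) with $m=k+1$. ∎

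## 6. Proof of Theorem 3

We build on the analysis of Karhunen–Loève sums in [FV10]. Choose $\sigma$ and reparametrise time as in §3.1. Write $X=\sum_m\xi_me_m$, where each vector of the orthonormal basis $(e_m)$ lies in one of the spaces $\mathcal H^j$. For a set $A$ of indices, put $X^A=\sum_{m\in A}\xi_me_m$, with covariances $R_j^A$. By (T3), the support of $\mathbf X$ is contained in the stated closure.

**Claim.** If $A_n$ are finite sets whose indicators converge pointwise, then $S(X^{A_n})$ converges in $p$-variation, in $L^2$.

Fix $s<t$, a finite set $A$, and $k\le3$. The $k$-th chaos component of $S^k_{s,t}(X^A)$ is the conditional expectation, given $(\xi_m)_{m\in A}$, of that of $\mathbf X^k_{s,t}$. It therefore has $L^2$ norm at most $C(t-s)^{k/(2\sigma)}$, and it converges along $A_n$.

By Wick's formula, the remaining terms at level two are the constants $\frac12R_j^A([s,t]^2)$. At level three they are integrals $\int_s^tg^A\,dX^{A,i}$, where $g^A(u)$ is one of
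$$\tfrac12R_j^A([s,u]^2),\qquad R_j^A([s,u]\times[u,t]),\qquad\tfrac12R_j^A([u,t]^2).$$
The series $\sum_m|e_m(t)|^2$ converges uniformly by Dini's theorem, so $R_j^{A_n}$ converges uniformly.

We also have $V_2(R_j^A;[s,t]^2)\le V_2(R_j;[s,t]^2)$. For two equal grids, this is monotonicity of the Hilbert–Schmidt norm on positive matrices. For two different grids, it follows from $\|MN^\top\|_{HS}^2\le\|MM^\top\|_{HS}\|NN^\top\|_{HS}$.

The increments of $g^A$ along a partition are linear combinations of increments of $R^A_j$ over two families of non-overlapping rectangles. So (T1) gives, for each $r>2$,
$$\|g^A\|_\infty+\|g^A\|_{r\text{-var}}\le C_r(t-s)^{1/\sigma}.$$
By interpolation, $g^{A_n}$ converges in $r$-variation for each $r>2$.

Choose $r>2$ with $1/r+1/\sigma>1$. The $L^2$ norm of $\int_s^t g\,dX^{A,i}$ is at most $\sup_{|h|_{\mathcal H}\le1}|\int_s^tg\,dh^i|$. By Young's inequality and (T3), this is at most $C(\|g\|_\infty+\|g\|_{r\text{-var}})(t-s)^{1/(2\sigma)}$.

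Thus $S^k_{s,t}(X^{A_n})$ converges in $L^2$, with norm at most $C(t-s)^{k/(2\sigma)}$. Hypercontractivity and Kolmogorov's criterion give uniform Hölder bounds of some exponent greater than $1/p$. Interpolation proves the claim.

Denote the limit by $\mathbf X^A$, where $A$ is the limiting set. Interlacing two sequences shows that it depends only on $A$. A diagonal argument shows that it is continuous in $A$.

Let $h\in\operatorname{span}(e_1,\dots,e_m)$ and put $B_n=\{1,\dots,m\}\cup\{l:l>n\}$. Then $\mathbf X^{B_n}\to S(X^{\{1,\dots,m\}})$. For any open neighbourhood $U$ of $S(h)$, we can therefore fix $n>m$ with $P(\mathbf X^{B_n}\in U)>0$.

For $l>n$, $S(X^{\{1,\dots,l\}})$ is a polynomial of degree at most three in $\xi'=(\xi_{m+1},\dots,\xi_n)$. Its coefficients are Banach-space valued and independent of $\xi'$. They converge in $L^2$ as $l\to\infty$, as one sees by integrating against Hermite polynomials in $\xi'$. Hence $\mathbf X=\Pi(\xi')$ for a random polynomial $\Pi$, independent of $\xi'$, with $\Pi(0)=\mathbf X^{B_n}$.

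Since $\xi'$ charges every neighbourhood of $0$, we get $P(\mathbf X\in U)>0$. Finally, such $h$ are dense in $\mathcal H$, and the Young lift is continuous on $\mathcal H$. ∎

## 7. Examples and sharpness

Suppose $\operatorname{Var}(\int f\,dX^j)\ge\int|\hat f|^2\phi$ for all step functions $f$, where $\int(1+|\xi|)^{-m}\phi(\xi)^{-1}d\xi<\infty$ for some $m$. By Parseval and Cauchy–Schwarz, $|\int fg|\le C_g\operatorname{Var}(\int f\,dX^j)^{1/2}$ for every $g\in C_c^\infty$. This gives Corollary 5(c). It covers fractional Brownian motion, and the integrated Matérn processes with $\phi=(1+\xi^2)^{-k}$, whose paths have any prescribed finite smoothness.

**Example 10 (CYR can fail).** Let $\rho\in[3/2,2)$ and $\varphi(t)=\sum_{n\ge0}2^{-n/\rho}\operatorname{dist}(2^nt,\mathbb Z)$. This function is $1/\rho$-Hölder. Its second differences show that it oscillates by at least $|I|^{1/\rho}/2$ on each dyadic interval $I$. So it has infinite $q$-variation for $q<\rho$.

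Put $X^j=B^j+\xi_j\varphi$, with independent standard Gaussians $\xi_j$ and fractional Brownian motions $B^j$ of Hurst index $1/(2\rho)$. Then (2) holds by [FV11, Example 1], and Corollary 5(c) holds. So Theorems 1–4 all apply. But finite $p$-variation of the paths requires $p\ge2\rho$, and $\varphi\in\mathcal H^j$ requires $q\ge\rho$. Thus $1/p+1/q\le3/(2\rho)\le1$.

**Example 11 ((H1) and (H2) do not suffice).** Let $X$ be a real Brownian motion conditioned on $\int_0^1e^u\,dX_u=0$. It satisfies (2) with $\rho=1$, and hence CYR.

Let $\mu$ and $\tau^2\asymp|I|^2$ be the mean and variance of $e^u$ for $u$ uniform on $I$. Define $h$ by
$$h'(u)=1_I(u)\,|I|^{-1}\big(1-\mu(e^u-\mu)/\tau^2\big).$$
Then $\int h'=1$ and $\int e^uh'=0$. So $h\in\mathcal H$ is a step across $I$, with $|h|^2_{\mathcal H}\le C|I|^{-3}$. By Cauchy–Schwarz, (H2) holds with $\alpha=3$.

Take $V_1=1$, $y_0=0$, and $V_0(y)=-y$ near $0$. On the positive-probability event that $X$ stays small, $Y_1=\int_0^1e^{u-1}dX_u=0$. So this elliptic equation has a solution whose law has an atom.

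**Proposition 12.** For each $\rho\in(1,2]$ there are $C_b^\infty$ vector fields and a planar Gaussian process with independent components, with the following properties. The process satisfies (2). A subsequence of its dyadic polygonal approximations converges almost surely as rough paths. For some $u_k\to\infty$,
$$P(\log|J_1|\ge u_k)\ge\exp(-\tfrac12u_k^{2/\rho}).$$
In particular, $E|J_1|=\infty$ when $\rho=2$.

*Proof.* Take $y_0=0\in\mathbb R^2$ and $V_0=0$. Near the origin let $V_1(y)=(y_2,0)$ and $V_2(y)=(0,y_1)$. Then $Y\equiv0$ and $J$ solves a linear equation.

Let $z$ be the $1$-periodic loop from the origin consisting of eight unit steps of equal duration: right, up, left, down, left, up, right, down. It has zero signed area. The solution matrix over one period is
$$M=\begin{pmatrix}-1&-5\\1&4\end{pmatrix},$$
which has determinant $1$ and trace $3$, and so is hyperbolic. It has a strictly invariant expanding cone. Hence there are a neighbourhood $\mathcal U$ of $M$ and $b>0$ such that, for large $N$, every product of $N$ matrices from $\mathcal U$ has norm at least $e^{2bN}$.

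Write $\lambda\cdot x=(\lambda_1x^1,\lambda_2x^2)$. Choose $\epsilon\in(0,1)$ such that the solution matrix of $\lambda\cdot z+\ell$ over one period lies in $\mathcal U$ whenever $\lambda\in[1,1+\epsilon]^2$ and $\ell$ has length at most $\epsilon$. Define
$$x_0=0,\qquad x_k(t)=x_{k-1}(t)+N_k^{-1/\rho}z(N_kt),\qquad Q_k=N_k^{1/\rho}[1,1+\epsilon]^2.$$
The $N_k$ are powers of two with $N_k\ge8N_{k-1}$, to be chosen inductively.

Over a period of length $1/N_k$, the path $N_k^{1/\rho}x_{k-1}$ has length at most $\operatorname{Lip}(x_{k-1})N_k^{1/\rho-1}$. So, for $N_k$ large,
$$|J_1(\lambda\cdot x_k)|\ge e^{2bN_k}\qquad\text{for all }\lambda\in Q_k.$$

Full periods of $z$ contribute nothing to the first two iterated integrals. The lift of $N^{-1/\rho}z(N\cdot)$ therefore has homogeneous $5/2$-variation norm $O(N^{2/5-1/\rho})$, which tends to zero. By continuity of translation by a Lipschitz path, $S(x_k)\to S(x_{k-1})$ as $N_k\to\infty$.

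We can thus choose $N_k$ growing so fast that $S(x_k)$ converges to a rough path $\mathbf x$ with $|J_1(\lambda\cdot\mathbf x)|\ge e^{bN_k}$ for all $k$ and all $\lambda\in Q_k$. Here we use continuity of the solution map and compactness of each $Q_k$. The underlying lacunary series $x$ is $1/\rho$-Hölder, and $x_k$ is its interpolation with mesh $1/(8N_k)$.

Set $X=K(\xi_1x^1,\xi_2x^2)$ with independent standard Gaussians $\xi_1,\xi_2$. It satisfies (2). For large $k$,
$$P(\log|J_1|\ge bN_k)\ge P(K\xi\in Q_k)\ge\exp(-4N_k^{2/\rho}/K^2).$$
Take $u_k=bN_k$ and $K$ large. ∎
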